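\documentclass{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm,includehead]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\TT{{\mathcal T}}
\newcommand\CC{{\mathcal C}}
\newcommand\eps{{\varepsilon}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\one{{\mathbf 1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Convergence to equilibrium for the Landau--Coulomb equation]
{Convergence to equilibrium for the inhomogeneous Landau equation with Coulomb potential under macroscopic bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of arbitrary size to the Landau equation with Coulomb potential on the three-dimensional torus, for initial data with Gaussian decay. We prove that a global classical solution whose mass and energy densities stay bounded is smooth uniformly in time and converges to the Maxwellian at the rate $e^{-\lambda t^{2/3}}$. Under the usual hydrodynamic bounds we also prove a priori estimates that confine any singularity to a fixed compact set of times and velocities. The proofs rest on a localised entropy inequality that propagates velocity moments with no pointwise control of the solution, and on two De Giorgi iterations.
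\end{abstract}

\maketitle

\section{Introduction}

A collisional plasma in the torus $\T^3=\R^3/\mathbb Z^3$ is described by a density $f(t,x,v)\ge0$ solving the \emph{spatially inhomogeneous Landau equation}
\begin{equation}\label{eq:landau}
\TT f:=\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f_{|t=0}=f_0 .
\end{equation}
We write $\nabla=\nabla_v$, $f_*=f(v_*)$ and $z=v-v_*$. For the Coulomb potential,
$$
Q(f,f)=\nabla\cdot\int_{\R^3}a(z)\,(f_*\nabla f-f\nabla_*f_*)\,dv_*,\qquad
a(z)=\frac{\Pi(z)}{|z|},\qquad \Pi(z)=I-\frac{z\otimes z}{|z|^2}.
$$
This is the case $\gamma=-3$ of the kernels $|z|^{\gamma+2}\Pi(z)$. Set $b=\nabla\cdot a=-2z/|z|^3$, so that $\nabla\cdot b=-8\pi\delta_0$. With $\bar a=a*f$ and $\bar b=b*f$,
$$
Q(f,f)=\nabla\cdot(\bar a\nabla f-\bar bf)=\bar a:\nabla^2f+8\pi f^2 .
$$

The total mass, momentum and energy are conserved, and we adopt the usual normalisation
\begin{equation}\label{eq:norm}
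\iint f\,(1,v,|v|^2)\,dx\,dv=(1,0,3).
\end{equation}
Let $\mu_\theta=(2\pi\theta)^{-3/2}e^{-|v|^2/2\theta}$ and $\mu=\mu_1$. The relative entropy $H(f|\mu)=\iint f\log(f/\mu)\ge0$ satisfies the $H$-theorem
\begin{equation}\label{eq:H}
H(f(t_2)|\mu)+\int_{t_1}^{t_2}\!\!\int_{\T^3}D(f)\,dx\,dt\le H(f(t_1)|\mu),\qquad t_1\le t_2,
\end{equation}
where
$$
D(f)=2\iint\frac1{|z|}\,\big|\Pi(z)(\nabla-\nabla_*)\sqrt{ff_*}\big|^2\,dv\,dv_* .
$$
One therefore expects that $f(t)\to\mu$. We ask what must be known about a solution far from equilibrium in order to prove this convergence with a rate.

\subsection{Existing results}

For the spatially homogeneous equation, Toscani and Villani \cite{TV} obtained polynomial rates for mollified soft potentials. Carrapatoso \cite{C}, whose paper is our starting point, proved polynomial convergence for $\gamma\in(-2,0)$ and exponential convergence for $\gamma\in(-1,0)$. He combined moment bounds, regularity estimates and the linearised theory. The Coulomb case was then treated by Carrapatoso, Desvillettes and He \cite{CDH}. In that case Golse, Gualdani, Imbert and Vasseur \cite{GGIV} proved partial regularity in time. Guillen and Silvestre \cite{GS} ruled out blow-up by showing that the Fisher information decreases, a property that the transport term destroys.

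For the inhomogeneous equation near $\mu$, global existence is due to Guo \cite{Guo}. Stretched exponential decay is due to Strain and Guo \cite{SG} and, in larger spaces, to Carrapatoso and Mischler \cite{CM}. Far from $\mu$, the theorem of Desvillettes and Villani \cite{DV} and its refinement in \cite{CM} give a rate \emph{provided} that high Sobolev norms are bounded uniformly in time and that a uniform lower bound holds.

The conditional regularity programme seeks to deduce these hypotheses from the \emph{hydrodynamic bounds}
\begin{equation}\label{eq:hydro}
0<m_0\le\int f\,dv\le M_0,\qquad\int f|v|^2\,dv\le E_0,\qquad\int f\log f\,dv\le H_0 .
\end{equation}
This was achieved for the Landau equation with $\gamma\in(-2,0)$ in \cite{GIMV,CSS,HS}, and for the non-cutoff Boltzmann equation outside the very soft range in \cite{IS}. Very soft potentials are listed as an open problem in \cite{IS2}. For the Coulomb potential, the bounds \eqref{eq:hydro} are supercritical with respect to the term $8\pi f^2$. The known regularity and continuation criteria \cite{HS,HST,SS,GHS} accordingly assume an $L^p$ or $L^\infty$ bound on $f$ itself.

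If only the upper bounds on mass and energy are kept, there is a difficulty even for $\gamma>-2$. The estimates of \cite{HST} then deteriorate in time and do not yield relaxation, as pointed out in \cite{Sil}.

\subsection{Main results and strategy}

\begin{definition}
A \emph{classical solution} on $[0,T)$, $0<T\le\infty$, is a nonnegative $C^\infty$ solution of \eqref{eq:landau}--\eqref{eq:norm} which, together with its derivatives, decays faster than any power of $|v|$, uniformly on $[0,T']\times\T^3$ for each $T'<T$.
\end{definition}

No quantitative bound is part of this definition. We always assume that
\begin{equation}\label{eq:f0}
f_0(x,v)\le C_0e^{-\alpha_0|v|^2}\qquad\text{for some }C_0,\alpha_0>0 ,
\end{equation}
and we consider two conditions, to hold for all $(t,x)$:
$$
\textbf{(H1)}\quad\int f\,\la v\ra^2\,dv\le M,\qquad\qquad
\textbf{(H2)}\quad\int\min(f,1)\,dv\ge m>0 .
$$
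Here $\la v\ra=(1+|v|^2)^{1/2}$. The bounds \eqref{eq:hydro} imply both conditions, since they give $\int_{f>K}f\,dv\le C/\log K$.

\begin{thm}[Convergence]\label{thm:conv}
Let $f$ be a classical solution on $[0,\infty)$ satisfying \eqref{eq:f0} and (H1). Then there are constants $C,\alpha,\lambda>0$, and $C_\ell$ for each $\ell\in\mathbb N$, such that for all $t\ge0$
$$
f(t,x,v)\le Ce^{-\alpha|v|^2},\qquad\|f(t)-\mu\|_{H^\ell(\T^3\times\R^3)}\le C_\ell\,e^{-\lambda t^{2/3}} .
$$
\end{thm}

The conclusion implies (H1). Hence a global solution relaxes in this sense if and only if its mass and energy densities are bounded. The exponent $2/3$ is that of the perturbative theory.

The constants in Theorem \ref{thm:conv} depend on the solution. When (H2) also holds we obtain a priori estimates.

\begin{thm}[Regularity for large times and large velocities]\label{thm:reg}
Let $f$ be a classical solution on $[0,T)$ satisfying \eqref{eq:f0}, (H1) and (H2). There are positive constants $T_*,V_*,\alpha,C,C_\ell$ and a function $\omega$ with $\omega(t)\to0$ as $t\to\infty$, all depending only on $M,m,C_0,\alpha_0$, such that for $t<T$:
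\begin{enumerate}[(i)]
\item $f(t,x,v)\le Ce^{-\alpha|v|^2}$ whenever $t\ge T_*$ or $|v|\ge V_*$;
\item $|\nabla^\ell_{t,x,v}f(t,x,v)|\le C_\ell\,e^{-\alpha|v|^2}$ for every $\ell$, whenever $t\ge T_*$;
\item $H(f(t)|\mu)\le\omega(t)$.
\end{enumerate}
\end{thm}

\begin{rem}
Both theorems are conditional: we do not prove (H1). Nor do we exclude a singularity in the compact region $t\le T_*$, $|v|\le V_*$. The time $T_*$ comes from a compactness argument and is not explicit.
\end{rem}

The proof has four parts.

\begin{enumerate}[(1)]
\item We localise in velocity the truncated entropy inequality of \cite{GGIV} (Section~\ref{sec:entropy}). A localisation for the homogeneous equation appears in \cite{GIJV}. In the form given here no derivative of $f$ remains in the error terms, and the only singular error is a Coulomb energy.

\item We propagate moments (Section~\ref{ssec:mom}). The homogeneous argument of \cite{CDH} multiplies a moment by the entropy dissipation, and this product cannot be integrated in $x$. We add to the moment a weighted sum of truncated entropies on dyadic shells, whose dissipation absorbs the singular collisions. This is the main new estimate.

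\item A De Giorgi iteration bounds $f$ wherever little mass lies above a given level (Section~\ref{ssec:reg}). This happens at large velocities by (2), and at large times by the $H$-theorem. We gain integrability from the Kolmogorov kernel, an idea from \cite{PP}.

\item A second iteration, which needs no ellipticity assumption, shows that (H2) holds automatically at large times (Section~\ref{ssec:low}). As in \cite{GIMV}, it uses velocity averaging.
\end{enumerate}
In Section~\ref{sec:conv} we combine these estimates with results of \cite{HS} and \cite{CM}.

\subsection{Notations}
We write $X\lesssim Y$ for $X\le CY$. Unless stated otherwise, constants depend only on $M,m,C_0,\alpha_0$. For a matrix $A$ we set $A(p,q)=Ap\cdot q$. For a level $k>0$,
$$
L_k=\log_+(f/k),\qquad h_k=fL_k-(f-k)_+\ge0,\qquad G_k=(\sqrt f-\sqrt k)_+ .
$$
As a function of $f$, $h_k$ is of class $C^1$ with derivative $L_k$.

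\section{The local entropy inequality}\label{sec:entropy}

In this section $(t,x)$ is fixed.

\subsection{Decomposition of the kernel}
Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\eta>0$ set $\chi_\eta(z)=\chi(|z|/\eta)$ and split
$$
a=a^-+a^+,\qquad a^-=\chi_\eta\,a,\qquad a^+=(1-\chi_\eta)\,a .
$$
Since $a(z)z=0$, the divergences $b^\pm=\nabla\cdot a^\pm$ are $b^-=\chi_\eta b$ and $b^+=(1-\chi_\eta)b$. Thus
\begin{equation}\label{eq:kernels}
|a^+|+\eta|b^+|+\eta^2|\nabla\cdot b^+|\lesssim\eta^{-1},\qquad
\|a^-\|_{L^1}+\eta\|b^-\|_{L^1}+\eta^2\|\nabla\cdot b^-\|_{TV}\lesssim\eta^2 .
\end{equation}
The following is a variant of the ellipticity estimate of \cite{DV0}.

\begin{lem}\label{lem:ell}
If $f(t,x,\cdot)$ satisfies (H1) and (H2), there are $c>0$ and $\eta_0\in(0,1/4]$, depending only on $M$ and $m$, such that
$$
\operatorname{tr}\bar a(v)\ge c\la v\ra^{-1},\qquad
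\bar a(v)\ge(a^+*f)(v)\ge c\la v\ra^{-3}I\quad\text{whenever }\eta\le\eta_0\la v\ra .
$$
\end{lem}

\begin{proof}
Let $R_0^2=2M/m$. Then $\min(f,1)$ has mass at least $m/2$ in $B_{R_0}$. Since $\operatorname{tr}a=2/|z|$, the first bound follows.

Let $e$ be a unit vector and define $\delta$ by $2\pi\delta^2R_0=m/4$. The cylinder $\{v_*:|z\times e|\le\delta\}$ meets $B_{R_0}$ in a set of volume at most $m/4$. So $f$ has mass at least $m/4$ in the rest of $B_{R_0}$. There $|z|\ge\max(\delta,|v|-R_0)\ge2\eta_0\la v\ra$ if $\eta_0$ is small, and hence
$$
a^+(z)(e,e)=|z\times e|^2|z|^{-3}\ge\delta^2(|v|+R_0)^{-3}.
$$
\end{proof}

\subsection{Dissipativity properties}

\begin{lem}\label{lem:local}
Let $k,\eta>0$ and $\Lambda\ge1/\eta$. Let $\zeta\in C_c^\infty(\R^3)$ satisfy $0\le\zeta\le1$, $|\nabla\zeta|\le\Lambda$ and $|\nabla^2\zeta|\le\Lambda^2$. Let $S$ contain the $2\eta$-neighbourhood of $\operatorname{supp}\zeta$, and set $g=f\one_{f>k}\one_S$. Under (H1),
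\begin{multline}\label{eq:local}
\int Q(f,f)\,L_k\zeta^2\,dv+4\int\zeta^2\,(a^+*f)(\nabla G_k,\nabla G_k)\,dv\\
\lesssim\Lambda^2(\eta^{-1}+k\eta^2)\int g\,(1+L_k^2)\,dv+\Lambda^2\iint\frac{g\,(1+L_k^2)\,g_*}{|z|}\,dv\,dv_* .
\end{multline}
\end{lem}

\begin{proof}
Drop the index $k$, and set $\psi=L\zeta^2$ and $u=(f-k)_+$. Then $\nabla h=L\nabla f$ and $f\nabla\psi=\zeta^2\nabla u+fL\nabla\zeta^2$. Hence, for any Lipschitz vector field $F$,
\begin{equation}\label{eq:drift}
\int fF\cdot\nabla\psi=\int\big(h\,F\cdot\nabla\zeta^2-u\,\zeta^2\,\nabla\cdot F\big).
\end{equation}
We split
$$
\int Q(f,f)\psi=-\iint a(f_*\nabla f-f\nabla_*f_*,\nabla\psi)=I_1+I_2+I_3 .
$$
Here $I_1$ has the kernel $a^+$. The terms $I_2$ and $I_3$ have the kernel $a^-$, and are restricted to $\{f_*\le k\}$ and $\{f_*>k\}$ respectively.

\medskip\noindent\textit{Step 1. Distant collisions.}
By \eqref{eq:drift} and an integration by parts,
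\begin{multline*}
I_1=-4\int\zeta^2(a^+*f)(\nabla G,\nabla G)\\
+\int h\big[(a^+*f):\nabla^2\zeta^2+2(b^+*f)\cdot\nabla\zeta^2\big]-\int u\zeta^2\,(\nabla\cdot b^+)*f .
\end{multline*}
By \eqref{eq:kernels}, the second line is $\lesssim\Lambda^2\eta^{-1}\int g(1+L^2)$.

\medskip\noindent\textit{Step 2. Close collisions with $f_*\le k$.}
Let $A=a^-*(f\one_{f\le k})$ and $F=b^-*\min(f,k)$. Then
$$
I_2=-\int A(\nabla f,\nabla\psi)+\int fF\cdot\nabla\psi,\qquad
|A|+\eta|F|+\eta^2|\nabla\cdot F|\lesssim k\eta^2 .
$$
Completing a square gives $-A(\nabla f,\nabla\psi)\le fL^2A(\nabla\zeta,\nabla\zeta)$. With \eqref{eq:drift} we obtain $I_2\lesssim\Lambda^2k\eta^2\int g(1+L^2)$.

\medskip\noindent\textit{Step 3. Close collisions with $f_*>k$.}
All integrals are now over $\{f>k,\ f_*>k\}$. Set $p=\nabla\log f$ and $X=\zeta p-\zeta_*p_*$, so that
$$
I_3=-\iint ff_*\,a^-(p-p_*,\ \zeta^2p+2L\zeta\nabla\zeta).
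$$
We symmetrise the term containing $\zeta^2p$ and use the identities
\begin{gather*}
a^-(p-p_*,\zeta^2p-\zeta_*^2p_*)=a^-(X,X)-(\zeta-\zeta_*)^2a^-(p,p_*),\\
\zeta(p-p_*)=X-(\zeta-\zeta_*)p_* .
\end{gather*}
This gives
\begin{align*}
I_3={}&-\iint ff_*\big[\tfrac12a^-(X,X)+2L\,a^-(X,\nabla\zeta)\big]\\
&+\frac12\iint(\zeta-\zeta_*)^2a^-(\nabla u,\nabla_*u_*)+2\iint fL\,(\zeta-\zeta_*)\,a^-(\nabla_*u_*,\nabla\zeta).
\end{align*}
The first line is at most $2\iint ff_*L^2a^-(\nabla\zeta,\nabla\zeta)$.

The integrals in the second line may be taken over $\R^3\times\R^3$, and we move all derivatives off $u$ and $u_*$. Since $|\zeta-\zeta_*|\le\Lambda|z|$, no mass appears on the diagonal. Summing over repeated indices,
$$
\big|\partial_i\partial_{*j}[(\zeta-\zeta_*)^2a^-_{ij}]\big|
+\big|\partial_i\zeta\ \partial_{*j}[(\zeta-\zeta_*)a^-_{ij}]\big|
\lesssim\frac{\Lambda^2}{|z|}\,\one_S(v)\one_S(v_*).
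$$
Therefore $I_3$ is bounded by the last term of \eqref{eq:local}.
\end{proof}

The errors in \eqref{eq:local} are sublinear in the $L^3$ norm, which the dissipation controls.

\begin{lem}\label{lem:interp}
Let $g\ge0$ with $\rho=\|g\|_{L^1}\le M$. Set $N=\|g\one_{g>4}\|_{L^3}$, $K=\rho^{1/4}N^{3/4}$ and $\hat g=g(1+\log_+^2g)$. Then
$$
\int\hat g\lesssim\rho+\rho^{1/6}K,\qquad\iint\frac{\hat g\,g_*}{|z|}\lesssim\rho^{2/3}(\rho+K).
$$
\end{lem}

\begin{proof}
Since $\hat g\lesssim g+g^{7/6}\one_{g>4}$, H\"older's inequality gives $\int\hat g\lesssim\rho+\rho^{11/12}N^{1/4}$. Split the potential of $g$ at $|z|=r$ and optimise in $r$, separately for $g\one_{g\le4}$ and $g\one_{g>4}$. This gives
$$
\sup_v\int\frac{g_*}{|z|}\,dv_*\lesssim\rho^{2/3}+(\rho N)^{1/2}.
$$
Multiply the two bounds, and use $\rho\le M$ and $\rho^{1-s}N^s\le\rho+K$ for $0\le s\le3/4$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

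Let $f$ be a classical solution on $[0,T)$. For a $C^{1,1}$ function $\beta$, writing $\beta=\beta(f)$, the chain rule gives
\begin{equation}\label{eq:beta}
\TT\beta=\nabla\cdot(\bar a\nabla\beta-\bar b\beta)-\beta''\,\bar a(\nabla f,\nabla f)+8\pi f\,(f\beta'-\beta).
\end{equation}
In Sections \ref{ssec:mom} and \ref{ssec:reg} we assume \eqref{eq:f0}, (H1) and (H2).

\subsection{Moments estimates}\label{ssec:mom}
Fix $\zeta\in C_c^\infty((1/2,4))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[1,2]$. For $R\in\{1,2,4,\dots\}$ set
$$
\zeta_R(v)=\zeta(\la v\ra/R),\qquad k_R=(4R)^{-5},\qquad S_R=\{R/4\le\la v\ra\le5R\}.
$$
For $n\ge6$ define
\begin{align*}
Y(t)&=\iint f\la v\ra^n\,dx\,dv+\sum_RR^{\,n-\frac16}\iint\zeta_R^2\,h_{k_R}\,dx\,dv,\\
Z(t)&=\iint f\la v\ra^{n-3}\,dx\,dv+\iint\la v\ra^{n-3-\frac16}\,\one_{f>(2\la v\ra)^{-5}}\,|\nabla\sqrt f|^2\,dx\,dv .
\end{align*}
On a compact time interval only finitely many terms of the sum are nonzero. By \eqref{eq:f0}, $Y(0)\le C$.

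\begin{prop}\label{prop:mom}
There are $c,C>0$, depending also on $n$, such that $Y'+cZ\le C$ on $[0,T)$.
\end{prop}

\begin{proof}
Let $\rho_R$, $N_R$, $K_R$ be the quantities of Lemma \ref{lem:interp} for $g=f\one_{S_R}$; they are functions of $(t,x)$. By (H1), $\rho_R\lesssim R^{-2}$. We have $f\le4G_1^2$ on $\{f>4\}$. The Sobolev inequality, applied to $G_1$ cut off to a slightly larger shell, therefore gives
\begin{equation}\label{eq:sob}
\sum_RR^{\,n-3-\frac16}\int(\rho_R+N_R)\,dx\lesssim Z .
\end{equation}

\noindent\textit{Step 1. The moment.}
For $w=\la v\ra^n$,
$$
\int Q(f,f)\,w\,dv=\iint ff_*\,(a:\nabla^2w+2b\cdot\nabla w)\,dv\,dv_* .
$$
Consider first the symmetric set $\mathcal A=\{|z|\le\frac12\max(\la v\ra,\la v_*\ra)\}$, on which $\frac12\le\la v\ra/\la v_*\ra\le2$. After symmetrisation the drift term has the integrand $ff_*\,b\cdot(\nabla w-\nabla_*w_*)$, which is nonpositive because $w$ is convex. By Lemma \ref{lem:interp}, the contribution of $\mathcal A$ is thus at most
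$$
C\sum_RR^{n-2}\iint_{S_R\times S_R}\frac{ff_*}{|z|}\lesssim\sum_RR^{\,n-3-\frac13}(\rho_R+K_R).
$$
Outside $\mathcal A$ we use
\begin{align*}
a:\nabla^2w+2b\cdot\nabla w&=\frac{n\la v\ra^{n-2}}{|z|^3}\Big(2\la v_*\ra^2-2\la v\ra^2+(n-2)\frac{|v\times v_*|^2}{\la v\ra^2}\Big)\\
&\le\frac{n\la v\ra^{n-2}}{|z|^3}\big(n\la v_*\ra^2-2\la v\ra^2\big).
\end{align*}
Integrate this against $f_*$. By (H1) the positive term gives at most $C\la v\ra^{n-5}$. For large $|v|$, the velocities $v_*\in B_{R_0}$ of Lemma \ref{lem:ell} show that the negative term gives at most $-c\la v\ra^{n-3}$. Hence
\begin{equation}\label{eq:m1}
\frac d{dt}\iint f\la v\ra^n+c\iint f\la v\ra^{n-3}\lesssim1+\sum_RR^{\,n-3-\frac13}\int(\rho_R+K_R)\,dx .
\end{equation}

\noindent\textit{Step 2. The entropies.}
Apply Lemma \ref{lem:local} with $\zeta_R$, $k_R$, $S_R$, $\eta=\eta_0R/2$ and $\Lambda=C/R$. We have $1+L_{k_R}^2\lesssim R^{1/12}(1+\log_+^2f)$. Lemmas \ref{lem:ell} and \ref{lem:interp} then give
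\begin{equation}\label{eq:m2}
\frac d{dt}\iint\zeta_R^2h_{k_R}+\frac c{R^3}\iint\zeta_R^2|\nabla G_{k_R}|^2\lesssim R^{-3+\frac1{12}}\int(\rho_R+R^{-\frac13}K_R)\,dx .
\end{equation}

\noindent\textit{Step 3. Absorption.}
Multiply \eqref{eq:m2} by $R^{n-1/6}$, sum over $R$ and add \eqref{eq:m1}. On $\{R\le\la v\ra\le2R\}$ we have $\zeta_R=1$ and $k_R\le(2\la v\ra)^{-5}$. Therefore
$$
Y'+cZ\lesssim1+\sum_RR^{n-3}\int\big(R^{-\frac1{12}}\rho_R+R^{-\frac13}K_R\big)\,dx .
$$
By Young's inequality, $R^{-1/3}K_R\le\eps R^{-1/6}N_R+C_\eps R^{-5/6}\rho_R$. For small $\eps$, the terms in $N_R$ are absorbed by \eqref{eq:sob}. What remains is a multiple of $\iint f\la v\ra^{n-3-1/12}$. This is at most $\eps'Z+C_{\eps'}$ for every $\eps'>0$.
\end{proof}

\subsection{Regularity estimates}\label{ssec:reg}
We recall a property of the Kolmogorov operator. Let $q=15/14$. Suppose that $W\ge0$ is smooth on $[t_1,t_2]\times\T^3\times\R^3$ with $t_2-t_1\le1$, has compact support in $v$, and vanishes at $t_1$. Then
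\begin{equation}\label{eq:kolm}
\TT W-\Delta W\le\nabla\cdot F_1+F_0\quad\Longrightarrow\quad\|W\|_{L^q}\lesssim\|F_1\|_{L^1}+\|F_0\|_{L^1}.
\end{equation}
Indeed, the fundamental solution $\Gamma\ge0$ is the periodisation in $x$ of
$$
c\,t^{-6}\exp\Big(-\frac{|v-v'|^2}{4t}-\frac{3\,|x-x'-t(v+v')/2|^2}{t^3}\Big).
$$
For $t\le1$, the $L^q_{x,v}$ norms of $\Gamma$ and $\nabla_{v'}\Gamma$ are $\lesssim t^{-1/2-6(1-1/q)}$. This function belongs to $L^q(0,1)$ because $q<14/13$. Duhamel's formula and Minkowski's inequality give \eqref{eq:kolm}.

Given $t_0\in(0,T)$ and $v_0\in\R^3$, we set
\begin{equation}\label{eq:cyl}
r_j=\tfrac12(1+2^{-j}),\quad I_j=(t_0-r_j,t_0]\cap[0,T),\quad B^j=B_{r_j}(v_0),\quad\CC_j=I_j\times\T^3\times B^j .
\end{equation}

\begin{prop}\label{prop:up}
There are $\eps_0,p>0$ with the following property. Let $k\in(0,1]$. If $t_0\le1$, assume that $f_0\le k$ on $\T^3\times B^0$. If
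$$
\Big(\int_{\CC_0}(f-k)_+\Big)\Big(\int_{\CC_0}|\nabla G_k|^2+G_k^2\Big)^3\le\eps_0\Big(\frac k{\la v_0\ra}\Big)^p ,
$$
then $f(t_0,x,v_0)\le2k$ for all $x\in\T^3$.
\end{prop}

\begin{proof}
Let $k_j=k(2-2^{-j})$ and
$$
e_j(t,x)=\|G_{k_j}\|^2_{H^1(B^j)},\qquad U_j=\int_{I_j\times\T^3}e_j,\qquad m_j=\int_{\CC_j}f\one_{f>k_j}.
$$
Write $X\preceq Y$ for $X\le C(2^j\la v_0\ra/k)^CY$. Set $g=f\one_{f>k_{j+1}}\one_{B^{j+1}}$. Then $g\preceq G_{k_j}^2$. The Sobolev and Hardy inequalities on the ball $B^j$ give
\begin{equation}\label{eq:hardy}
\|g\|_{L^1_v}+\|g\|_{L^3_v}+\sup_{v_*}\int\frac g{|z|^2}\,dv\preceq e_j .
\end{equation}

\noindent\textit{Step 1. Entropy estimate.}
Apply Lemma \ref{lem:local} at the level $k_{j+1}$, with $\zeta=1$ on $B^{j+2}$, $S=B^{j+1}$, $\eta=2^{-j-5}\eta_0$ and $\Lambda=C2^j$. By Lemma \ref{lem:interp} and \eqref{eq:hardy}, the right-hand side of \eqref{eq:local} is $\preceq\|g\|_{L^1_v}^{1/4}e_j^{3/4}$. The same bound holds for $\int\zeta^2h_{k_{j+1}}\,dv$ and for $\int g\,dv$.

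Now integrate in $(t,x)$ against a time cut-off that vanishes at $t_0-r_{j+1}$ and equals $1$ on $I_{j+2}$. There is no contribution from $t=0$, by the assumption on $f_0$. Lemma \ref{lem:ell} and H\"older's inequality yield
\begin{equation}\label{eq:dg1}
U_{j+2}\preceq m_{j+1}^{1/4}\,U_j^{3/4}.
\end{equation}

\noindent\textit{Step 2. Gain of integrability.}
Let $\beta$ be smooth and convex, with $\beta=0$ on $[0,k_{j+1}]$ and $\beta'=1$ beyond $(k_{j+1}+k_{j+2})/2$. Then $f\beta'-\beta=\int_0^fs\beta''(s)\,ds\le2k$. By \eqref{eq:beta},
$$
\TT\beta\le\nabla\cdot J+16\pi kg\quad\text{in }\CC_{j+1},\qquad J=\bar a\nabla\beta-\bar b\beta .
$$
In $B^{j+1}$ we have $\beta\le g$ and $|\nabla\beta|\le2\sqrt g\,|\nabla G_{k_j}|$. By (H1) and the Cauchy--Schwarz inequality,
$$
|\bar b|+|\bar a|^2\lesssim\int f_*|z|^{-2}\,dv_* .
$$
Thus \eqref{eq:hardy} and (H1) give $\int_{B^{j+1}}(|J|+|\nabla\beta|+\beta)\,dv\preceq e_j$.

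Apply \eqref{eq:kolm} to $W=\varphi\beta$, where $\varphi(t,v)$ is a cut-off between $\CC_{j+2}$ and $\CC_{j+1}$, with
$$
F_1=\varphi J-\nabla W,\qquad F_0=\beta\,\partial_t\varphi-J\cdot\nabla\varphi+16\pi k\varphi g .
$$
We get $\|W\|_{L^q}\preceq U_j$. Since $f\preceq W^q$ on $\CC_{j+2}\cap\{f>k_{j+2}\}$, it follows that
\begin{equation}\label{eq:dg2}
m_{j+2}\preceq U_j^q .
\end{equation}

\noindent\textit{Step 3. Iteration.}
The sequence $U_j$ is nonincreasing, so \eqref{eq:dg1} and \eqref{eq:dg2} give $U_{j+3}\preceq U_j^{(q+3)/4}$. The exponent is larger than $1$. Hence $U_j\to0$ as soon as $U_2\le c\,(k/\la v_0\ra)^{C}$, for suitable constants $c$ and $C$.

We have $m_1\le3\int_{\CC_0}(f-k)_+$. By \eqref{eq:dg1} with $j=0$, the required smallness of $U_2$ follows from the hypothesis if $p$ is large and $\eps_0$ is small. Therefore $f\le2k$ on $\bigcap_j\CC_j$.
\end{proof}

Proposition \ref{prop:mom} alone allows $Y$ to grow linearly in time. We now remove this growth. The Gaussian barrier in Step 2 follows \cite{CSS}. From now on $n=16+3p/2$.

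\begin{prop}\label{prop:tail}
There are $V_*,\alpha,C>0$ such that $f\le Ce^{-\alpha|v|^2}$ for all $t<T$ and $|v|\ge V_*$. Moreover $Y\le C$, and $\int_IZ\,dt\le C$ for every interval $I\subset[0,T)$ of length at most $1$.
\end{prop}

\begin{proof}
Fix $T'<T$ and set $P=1+\sup_{[0,T']}Y<\infty$. We work on $[0,T']$, with constants independent of $T'$ and $P$.

\medskip\noindent\textit{Step 1. Polynomial decay.}
By Proposition \ref{prop:mom}, $\int_IZ\lesssim P$ when $|I|\le1$. Take $k=\la v_0\ra^{-5}$, so that $k\ge(2\la v\ra)^{-5}$ on $B_1(v_0)$. Both integrals in Proposition \ref{prop:up} are then $\lesssim P\la v_0\ra^{4-n}$. The smallness condition there holds if
$$
CP^4\la v_0\ra^{-48-6p}\le\eps_0\la v_0\ra^{-6p}.
$$
The condition on $f_0$ holds for large $|v_0|$ by \eqref{eq:f0}. Hence, for any sufficiently large constant $C_1$,
\begin{equation}\label{eq:poly}
f\le2\la v\ra^{-5}\qquad\text{for }\la v\ra\ge V:=C_1P^{1/12}.
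\end{equation}

\noindent\textit{Step 2. Gaussian decay.}
Let $\la v\ra\ge2V$. We have $\bar a(v,v)=\int f_*|v\times z|^2|z|^{-3}\,dv_*$. Where $|z|\ge\la v\ra/2$ we use $|v\times z|\le|v||v_*|$ and (H1). Where $|z|<\la v\ra/2$ we use $|v\times z|\le|v||z|$ and \eqref{eq:poly}. Both parts are $\lesssim\la v\ra^{-1}$. With Lemma \ref{lem:ell}, the function $\Phi=e^{-\alpha(\la v\ra^2-4V^2)}$ satisfies
\begin{align*}
\bar a:\nabla^2\Phi+8\pi f\Phi&=\big(4\alpha^2\bar a(v,v)-2\alpha\operatorname{tr}\bar a+8\pi f\big)\Phi\\
&\le\big(C\alpha^2-2c\alpha+16\pi\la v\ra^{-4}\big)\la v\ra^{-1}\Phi\le0,
\end{align*}
once we fix $\alpha\le\alpha_0$ small and then $C_1$ large.

Both $f$ and $\Phi$ vanish at infinity. We have $f\le(2+C_0)\Phi$ at $t=0$ and on $\{\la v\ra=2V\}$. The maximum principle for the linear operator $\TT-\bar a:\nabla^2-8\pi f$ extends this inequality to $\{\la v\ra\ge2V\}$. In particular
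\begin{equation}\label{eq:gauss}
f\le(2+C_0)\,e^{-\alpha\la v\ra^2/2}\qquad\text{for }\la v\ra\ge3V .
\end{equation}

\noindent\textit{Step 3. The uniform bound.}
By \eqref{eq:gauss}, the velocities $\la v\ra\ge3V$ in the moment and the shells $R\ge6V$ in the sum contribute at most $C$ to $Y$. For the other shells, Lemma \ref{lem:interp} gives $\int\zeta_R^2h_{k_R}\,dv\lesssim R^{1/12}(\rho_R+N_R)$. Using \eqref{eq:sob} we obtain $Y\le C+CV^4Z$.

Proposition \ref{prop:mom} now gives $Y'\le C-cV^{-4}Y$. Hence $P\lesssim V^4\lesssim P^{1/3}$, so $P$ and $V$ are bounded independently of $T'$. We conclude from \eqref{eq:gauss}, after renaming $\alpha$.
\end{proof}

\subsection{Lower bounds}\label{ssec:low}
Here we assume only (H1), so $\bar a$ may degenerate. We use a quantitative averaging lemma in the spirit of \cite{GLPS,DLM}.

\begin{lem}\label{lem:avg}
Let $\TT u=\sum_{|\nu|\le2}\partial_v^\nu g_\nu$ on $\R\times\T^3\times\R^3$. Assume that $u$ and the measures $g_\nu$ are supported in a fixed ball in $v$, and that
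$$
\|u\|_{L^1}+\|u\|_{L^2}^2+\sum_\nu\|g_\nu\|_{TV}\le X .
$$
Then for each $\Lambda\ge1$ we can write $\int u\,dv=\rho_0+\rho_1+\rho_2$, with
$$
\|\rho_0\|_{L^\infty}+\Lambda^{-1}\|\nabla_{t,x}\rho_0\|_{L^\infty}\lesssim\Lambda^4X,\qquad
\|\rho_1\|_{L^1}+\|\rho_2\|_{L^2}^2\lesssim\Lambda^{-1/4}X .
$$
In particular $|\{\int u\,dv>\sigma\}|\lesssim\sigma^{-3}X^{17/16}$ for $0<\sigma\le1$.
\end{lem}

\begin{proof}
Use a Littlewood--Paley decomposition in $(t,x)$. The frequencies $\lesssim\Lambda$ form $\rho_0$, whose bounds are Bernstein's inequality. At a dyadic frequency $\lambda>\Lambda$, put $\delta=\lambda^{3/4}$ and write
$$
u=(\delta+\TT)^{-1}\TT u+\delta(\delta+\TT)^{-1}u .
$$
The velocity integral of the first term is
$$
\sum_\nu\int_0^\infty\!\!\int e^{-\delta s}\,(s\partial_x)^\nu g_\nu(t-s,x-sv,v)\,dv\,ds .
$$
Its part at frequency $\lambda$ has $L^1$ norm $\lesssim\lambda^2\delta^{-3}X=\lambda^{-1/4}X$.

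For $|(\tau,\xi)|\sim\lambda$, the integral of $\delta^2/(\delta^2+(\tau+v\cdot\xi)^2)$ over the ball in $v$ is $\lesssim\delta/\lambda$. By Plancherel's theorem, the velocity integral of the second term has squared $L^2$ norm $\lesssim\lambda^{-1/4}X$ at this frequency. Summing over $\lambda$ gives $\rho_1$ and $\rho_2$.

For the last assertion take $\Lambda^4=c\sigma/X$, so that $|\rho_0|\le\sigma/3$, and apply Chebyshev's inequality to $\rho_1$ and $\rho_2$. If this $\Lambda$ is less than $1$, the trivial bound $X/\sigma$ suffices.
\end{proof}

\begin{lem}\label{lem:w}
Let $k>0$ and $w=(k-f)_+$. Let $I=(t_1,t_2]\subset(0,T)$, let $B$ be a ball, and set
$$
s(t,x)=|\{v\in B:f<k\}|,\qquad X=\int_{I\times\T^3}s^{2/3}.
$$
Let $\zeta(t,v)\in[0,1]$ be smooth, vanish at $t_1$ and for $v\notin B$, and have derivatives of orders one and two bounded by $\kappa\ge1$. Then
$$
\int_{I\times\T^3\times B}\zeta^2\,\bar a(\nabla w,\nabla w)\le C\kappa^2X,
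$$
and $u=\one_I\zeta^2w^2$ satisfies the hypotheses of Lemma \ref{lem:avg} with the bound $C\kappa^2X$. The constant $C$ depends only on $M$, $k$ and an upper bound for the radius of $B$.
\end{lem}

\begin{proof}
Use \eqref{eq:beta} with $\beta=w^2$, and eliminate $\bar b$ through $\bar b\beta=\nabla\cdot(\bar a\beta)-\bar a\nabla\beta$. This gives
\begin{equation}\label{eq:w}
\TT w^2=4\nabla\cdot(w\,\bar a\nabla w)-\nabla^2:(\bar aw^2)-2\,\bar a(\nabla w,\nabla w)+O(\one_{f<k}).
\end{equation}
For any set $E$ we have $\int_E|v-v_*|^{-1}\,dv\lesssim|E|^{2/3}$. So (H1) gives
$$
\int_B(1+|\bar a|)\one_{f<k}\,dv\le Cs^{2/3}.
$$
Multiply \eqref{eq:w} by $\zeta^2$ and commute $\zeta^2$ with the derivatives. We obtain
$$
\TT(\zeta^2w^2)=-2d+\sum_{|\nu|\le2}\partial_v^\nu g_\nu,\qquad d=\zeta^2\bar a(\nabla w,\nabla w),
$$
where $\sum_\nu\|g_\nu\|_{L^1}\le C\kappa^2X+C\kappa X^{1/2}\|d\|_{L^1}^{1/2}$. Integrating this equation yields $\|u(t_2)\|_{L^1}+\|d\|_{L^1}\le C\kappa^2X$. The factor $\one_I$ only adds the measure $-u(t_2)\delta_{t=t_2}$ to $\TT u$.
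\end{proof}

\begin{prop}\label{prop:low}
Let $k\in(0,1]$, $t_0\ge1$ and $v_0=0$ in \eqref{eq:cyl}. There is $\eps_1=\eps_1(M,k)>0$ such that
$$
|\CC_0\cap\{f<k\}|\le\eps_1\quad\Longrightarrow\quad f(t_0,x,v)\ge k/2\ \text{ for all }x\in\T^3,\ |v|\le1/2 .
$$
\end{prop}

\begin{proof}
Constants here depend on $M$ and $k$. Set
$$
w_j=(kr_j-f)_+,\qquad s_j(t,x)=|\{v\in B^j:w_j>0\}|,\qquad X_j=\int_{I_j\times\T^3}s_j^{2/3}.
$$
Both $s_j$ and $X_j$ are nonincreasing in $j$, and $X_0\le\eps_1^{2/3}$.

Apply Lemma \ref{lem:w} to $w_j$, with a cut-off between $\CC_{j+1}$ and $\CC_j$. On $I_{j+1}\times\T^3$ we have $s_{j+1}\le C4^j\int u\,dv$. Together with Lemma \ref{lem:avg} this gives, for $0<\sigma\le1$,
\begin{equation}\label{eq:l1}
\int_{\CC_{j+1}}\bar a(\nabla w_j,\nabla w_j)\le C^{j+1}X_j,\qquad
\big|(I_{j+1}\times\T^3)\cap\{s_{j+1}>\sigma\}\big|\le C^{j+1}\sigma^{-3}X_j^{17/16}.
\end{equation}

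Let $\sigma\le|B_{1/2}|/2$, and consider a point $(t,x)$ where $s_{j+1}\le\sigma$. There $f\ge k/2$ on half of $B_{1/2}$, so Lemma \ref{lem:ell} gives $\bar a\ge cI$ on $B_1$. Moreover $w_{j+1}$ vanishes on half of $B^{j+2}$. The Poincar\'e--Sobolev inequality therefore yields
$$
s_{j+2}^{1/3}\le C4^j\|w_{j+1}\|_{L^6(B^{j+2})}^2\le C4^j\int_{B^{j+2}}\bar a(\nabla w_{j+1},\nabla w_{j+1})\,dv .
$$
At such points $s_{j+2}^{2/3}\le\sigma^{1/3}s_{j+2}^{1/3}$, and at the other points $s_{j+2}\le|B_1|$. By \eqref{eq:l1},
$$
X_{j+2}\le C^{j+1}\big(\sigma^{1/3}X_j+\sigma^{-3}X_j^{17/16}\big).
$$
If $X_j>0$, we choose $\sigma=X_j^{1/64}$, which is admissible when $\eps_1$ is small. Then $X_{j+2}\le C^{j+1}X_j^{1+1/192}$. Hence $X_j\to0$ for small $\eps_1$, and the claim follows by continuity of $f$.
\end{proof}

\section{Convergence to equilibrium}\label{sec:conv}

We shall use three known results, stated here for the Coulomb potential.

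\begin{enumerate}[(A)]
\item \emph{Entropy dissipation} \cite[Theorem 1]{D}. If $g\ge0$, $\int g\ge1/2$ and $\int g\,(\la v\ra^2+|\log g|)\le L$, then $\int\la v\ra^{-3}|\nabla\sqrt g|^2\le C_L(1+D(g))$.

\item \emph{Smoothing} \cite[Theorem 1.2]{HS}. Let $f$ be a bounded solution on $[0,1]$ satisfying \eqref{eq:hydro} and \eqref{eq:f0}, with $\int f|v|^5\,dv$ bounded in $(t,x)$. Then $|\nabla^\ell_{t,x,v}f(1,x,v)|\le C_\ell\,e^{-\alpha|v|^2}$ for all $\ell$. The constants $\alpha>0$ and $C_\ell$ depend only on these bounds.

\item \emph{Relaxation of uniformly smooth solutions} \cite[Corollary 1.4]{CM}. Let $f$ be a global solution satisfying \eqref{eq:norm}. Suppose that, uniformly in time, $f$ is bounded in $H^\ell_{x,v}$ for a sufficiently large $\ell$, that $\iint fe^{\kappa\la v\ra^2}$ is bounded for some $\kappa\in(0,1/2)$, and that $\int f\,dv\ge c>0$ for all $x$. Then $\|f(t)-\mu\|_{H^2_xL^2_v}\le Ce^{-\lambda t^{2/3}}$ for some $C,\lambda>0$.
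\end{enumerate}

\subsection{Solutions with small dissipation}
The next lemma is of a classical type, see \cite{D0,L}. We give a proof because it must allow for vacuum.

\begin{lem}\label{lem:comp}
Let $f^i$, $i\ge1$, be classical solutions on $[0,i)$ satisfying (H1) with the same constant $M$. Assume that $H(f^i(0)|\mu)$ is bounded and that $\int_0^i\int_{\T^3}D(f^i)\to0$. Then a subsequence converges in $L^1((0,1)\times\T^3\times\R^3)$ to $\mu_\theta$, for some $\theta\in(0,1]$.
\end{lem}

\begin{proof}
\textit{Step 1. Velocity averages.}
By the entropy and energy bounds, a subsequence converges weakly in $L^1$ on bounded time intervals. Call the limit $F$. By Lemmas \ref{lem:avg} and \ref{lem:w}, the averages $\int(k-f^i)_+^2\zeta^2\,dv$ are relatively compact in $L^1_{loc}((0,\infty)\times\T^3)$, for each $k>0$ and $\zeta\in C_c^\infty(\R^3)$.

By equi-integrability, $(k^2-(k-f^i)_+^2)/2k\to f^i$ in $L^1_{loc}$ as $k\to\infty$, uniformly in $i$. Every test function is a difference of two squares of nonnegative test functions. Hence $\int f^i\psi\,dv\to\int F\psi\,dv$ strongly in $L^1_{loc}$ for all $\psi\in C_c^\infty(\R^3)$. These averages are bounded by (H1), so $f^if^i_*\to FF_*$ in distributions.

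\medskip\noindent\textit{Step 2. The limit.}
By the Cauchy--Schwarz inequality,
$$
\iint|z|^{-1/2}\,|\Pi(z)(\nabla-\nabla_*)(f^if^i_*)|\,dv\,dv_*\le M\sqrt{2D(f^i)} .
$$
This has two consequences. First, $z\times(\nabla-\nabla_*)(FF_*)=0$, so $FF_*$ is constant on collision spheres. By Boltzmann's characterisation of equilibria (see \cite{V}), $F(t,x,\cdot)$ is a Maxwellian or zero for almost every $(t,x)$. Second, the symmetrised weak form of $Q$ gives $|\int Q(f^i,f^i)\psi\,dv|\le C_\psi D(f^i)^{1/2}$. Hence $\TT F=0$, that is, $F=F_0(x-tv,v)$.

The translates $F(\cdot+l)$, restricted to $0<t<1$, are equi-integrable and have uniformly small energy tails. As $l\to\infty$ they converge weakly to $\int F_0\,dx$, by the Riemann--Lebesgue lemma. By the averaging lemma \cite{GLPS}, their mass, momentum and energy densities converge strongly.

These translates are Maxwellian in $v$, so they converge in $L^1$ to the Maxwellian with the limiting moments. It has the form $\mu_\theta$ with $0<\theta\le1$. But $\|F(t)-\mu_\theta\|_{L^1}$ does not depend on $t$. Thus $F=\mu_\theta$.

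\medskip\noindent\textit{Step 3. Strong convergence.}
Along a further subsequence and for almost every $(t,x)$, we have $D(f^i)\to0$ and $f^i(t,x,\cdot)\to\mu_\theta$ weakly as measures. These measures are tight by (H1). Let
$$
E_{i,L}=\Big\{(t,x):\int f^i(\la v\ra^2+|\log f^i|)\,dv\le L\Big\}.
$$
By (A) and Rellich's theorem, $\one_{E_{i,L}}\|f^i-\mu_\theta\|_{L^1_v}\to0$ almost everywhere. The complement of $E_{i,L}$ in $(0,1)\times\T^3$ has measure at most $C/L$. Since $\|f^i-\mu_\theta\|_{L^1_v}\le M+1$, we conclude by letting $i\to\infty$ and then $L\to\infty$.
\end{proof}

\subsection{Regularity for large times}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
The bound for $|v|\ge V_*$ is Proposition \ref{prop:tail}.

\medskip\noindent\textit{Step 1. Decay of the entropy.}
Suppose that (iii) fails. Since the entropy is nonincreasing, there are $\eps>0$ and solutions, with the same constants $M,m,C_0,\alpha_0$, whose relative entropy exceeds $\eps$ on $[0,i^2]$. By \eqref{eq:H}, one of the $i$ consecutive subintervals of length $i$ carries dissipation at most $C/i$. Translate it to $[0,i)$ and call the resulting solution $f^i$.

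By Lemma \ref{lem:comp}, a subsequence converges in $L^1$ to some $\mu_\theta$. The Gaussian tails of Proposition \ref{prop:tail} allow us to pass to the limit in the energy, so $\theta=1$. Moreover
$$
\int_{S_R}f^{5/3}\one_{f>4}\,dv\le\rho_R^{2/3}N_R .
$$
By \eqref{eq:sob} and Proposition \ref{prop:tail}, $f^i$ is therefore bounded in $L^{5/3}((0,1)\times\T^3\times\R^3)$. With the Gaussian tails this gives $\int_0^1H(f^i|\mu)\,dt\to0$, a contradiction.

\medskip\noindent\textit{Step 2. Boundedness.}
Let $t_0>1$ and $|v_0|\le V_*$, and take $k=1$ in Proposition \ref{prop:up}. The second integral there is bounded, by Proposition \ref{prop:tail}. Since $\mu\le1$, the Csisz\'ar--Kullback--Pinsker inequality gives
$$
\int_{\CC_0}(f-1)_+\le\sup_{t_0-1\le t\le t_0}\|f(t)-\mu\|_{L^1}\le\sqrt{2\,\omega(t_0-1)} .
$$
Hence $f(t_0,x,v_0)\le2$ for $t_0\ge T_0$, where $T_0$ depends only on $M,m,C_0,\alpha_0$. This proves (i).

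\medskip\noindent\textit{Step 3. Derivatives.}
For $t\ge T_0$, the Gaussian bound and (H2) imply \eqref{eq:hydro} and bound all local moments. We apply (B) on $[t-1,t]$ for each $t\ge T_*:=T_0+1$. After decreasing $\alpha$, this gives (ii).
\end{proof}

\subsection{Stretched exponential convergence}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
\textit{Step 1. Condition (H2) holds for large times.}
Suppose that there are no $T_1$ and $m>0$ for which (H2) holds on $[T_1,\infty)$. Then there are $t_i\to\infty$ and $x_i\in\T^3$ with
$$
\int\min(f(t_i,x_i,v),1)\,dv\to0 .
$$
By \eqref{eq:H}, Lemma \ref{lem:comp} applies to $f^i=f(t_i-1+\cdot)$. So a subsequence converges in $L^1$ to some $\mu_\theta$. Choose $k\in(0,1]$ with $\mu_\theta\ge2k$ on $B_1$. Then the measure of $\{f^i<k\}$ in $(0,1)\times\T^3\times B_1$ tends to zero. For large $i$, Proposition \ref{prop:low} gives $f(t_i,x_i,\cdot)\ge k/2$ on $B_{1/2}$, a contradiction.

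\medskip\noindent\textit{Step 2. A Gaussian bound up to time $T_1$.}
On $[0,T_1]$ the functions $f$ and $|\bar a|$ are bounded by some constant $K$, since $f$ is a classical solution. The function
$$
C_0\exp\big(8\pi Kt-\alpha(t)|v|^2\big),\qquad\alpha(t)=\frac{\alpha_0}{1+4K\alpha_0t},
$$
is a supersolution for $\TT-\bar a:\nabla^2-8\pi f$. It therefore dominates $f$ on $[0,T_1]$.

\medskip\noindent\textit{Step 3. Conclusion.}
By Steps 1 and 2, Theorem \ref{thm:reg} applies to $f(T_1+\cdot)$. On the remaining compact time interval we use the smoothness of $f$ and the argument of Step 2. We find that $f\le Ce^{-\alpha|v|^2}$ and that $f$ is bounded in every $H^\ell_{x,v}$, uniformly for $t\ge0$.

For $t\ge T_1$ we also have $\int f\,dv\ge m$. Thus (C) gives $\|f(t)-\mu\|_{L^2}\le Ce^{-2\lambda t^{2/3}}$ for some $\lambda>0$. The interpolation inequality $\|g\|_{H^\ell}^2\le C_\ell\|g\|_{L^2}\|g\|_{H^{2\ell}}$ completes the proof.
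\end{proof}

\end{document}
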